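\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\G}{\Gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\calR}{\mathcal R}
\newcommand{\sfL}{\mathsf L}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\title{Approximation by cubulations detects constant curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brody and Reyes showed that the metric of a closed arithmetic hyperbolic manifold of simplest type is a limit of cubulations. We prove a local converse. In every dimension at least six, a closed Riemannian manifold whose curvature tensor is smoothly close to the hyperbolic one is approximable by cubulations only if its curvature is constant. The same holds for approximation by spaces with measured walls, and by convex-cocompact actions on real hyperbolic spaces of any dimension.

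In dimensions at most four this rigidity fails completely: up to scale, every almost hyperbolic metric has exactly the marked length spectrum of an action on infinite-dimensional real hyperbolic space.
\end{abstract}

\maketitle

\section{Introduction}

The distance between two points of real hyperbolic space is the measure of the set of hyperplanes separating them. In a $\mathrm{CAT}(0)$ cube complex it is the number of such hyperplanes. It is natural to ask which Riemannian metrics can be recovered, at large scale, by counting walls.

Let $M$ be a closed negatively curved manifold with fundamental group $\G$ and universal cover $(X,d)$, and fix $o\in X$. We say that $M$ is \emph{approximable by cubulations} if for every $\lambda>1$ there are a geometric action of $\G$ on a $\mathrm{CAT}(0)$ cube complex, a vertex $x$, and constants $c,A>0$ such that
\[
\lambda^{-1}d(o,go)-A\le c\,d_{\mathrm{comb}}(x,gx)\le \lambda\, d(o,go)+A\qquad\text{for all }g\in\G .
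\]
Solving a conjecture of Futer and Wise \cite{FW}, Brody and Reyes proved that this holds for hyperbolic $3$-manifolds and for arithmetic hyperbolic manifolds of simplest type \cite{BR}. For surfaces they proved it for every negatively curved metric. They asked about variable curvature in dimension three, and suggested that metrics near the hyperbolic one might be approximable \cite[Question~10.3]{BR}. This is a case of the following problem; see also \cite[Question~7.9]{FW}.

\begin{question}\label{q.main}
Which negatively curved Riemannian metrics are approximable by cubulations?
\end{question}

The classical obstructions, property (T) \cite{NR} and the K\"ahler condition \cite{DP}, concern the group, and say nothing once $\G$ is cubulable. We find an obstruction that depends on the metric, and that is sensitive to every small departure from constant curvature.

\subsection{Rigidity in high dimensions}

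We call $M$ \emph{$\ep$-almost hyperbolic} if its sectional curvatures lie in $[-1-\ep,-1]$ and its curvature tensor satisfies $|\nabla^j\mathrm{Rm}|\le\ep$ for $1\le j\le 1/\ep$. After rescaling, this holds on a $C^\infty$-neighborhood of any hyperbolic metric. We do not assume that $M$ carries a hyperbolic metric.

\begin{theorem}\label{thm.cub}
For every $n\ge 6$ there is $\ep>0$ such that every closed $\ep$-almost hyperbolic $n$-manifold that is approximable by cubulations has constant curvature.
\end{theorem}

Together with \cite[Theorem~1.3]{BR}, this answers Question~\ref{q.main} near the arithmetic metrics.

\begin{corollary}
Let $M$ be a closed arithmetic hyperbolic manifold of simplest type and dimension at least $6$. A Riemannian metric on $M$ that is $C^\infty$-close enough to the hyperbolic one is approximable by cubulations if and only if it has constant curvature.
\end{corollary}

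We deduce Theorem~\ref{thm.cub} from a stronger statement.

\begin{definition}\label{def.neg}
The manifold $M$ is \emph{asymptotically of negative type} if for every $\lambda>1$ there are an affine isometric action of $\G$ on a real Hilbert space, a point $y$ of it, and $A>0$ such that
\[
\lambda^{-1}d(o,go)-A\le \|gy-y\|^2\le \lambda\, d(o,go)+A\qquad\text{for all }g\in\G .
\]
\end{definition}

The combinatorial metric of a $\mathrm{CAT}(0)$ cube complex is equivariantly the square of a Hilbert distance \cite{NR}. So is the metric of any space with measured walls, and of any real hyperbolic space \cite{FH,Ro}. Hence a manifold that can be approximated by actions of any of these kinds is asymptotically of negative type.

\begin{theorem}\label{thm.rigid}
For every $n\ge6$ there is $\ep>0$ such that a closed $\ep$-almost hyperbolic $n$-manifold is asymptotically of negative type if and only if it has constant curvature.
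\end{theorem}

In particular, if the curvature of such a manifold is not constant, then its universal cover has no isometric embedding in $L^1$.

\subsection{Flexibility in low dimensions}

Theorem~\ref{thm.rigid} needs a hypothesis on the dimension. We write $\Hy^\infty$ for the separable infinite-dimensional real hyperbolic space.

\begin{theorem}\label{thm.flex}
There is $\ep>0$ such that the following holds. If $M$ is a closed $\ep$-almost hyperbolic manifold of dimension $n\le4$, then there are an isometric action of $\G$ on $\Hy^\infty$ and a point $p\in\Hy^\infty$ such that
\[
\sup_{g\in\G}\,\bigl|4\,d_{\Hy^\infty}(p,gp)-d(o,go)\bigr|<\infty .
\]
In particular, $M$ is asymptotically of negative type.
\end{theorem}

By Crofton's formula \cite{Ro}, applied in the finite-dimensional subspaces spanned by the orbit, the lengths of the closed geodesics of $M$ are then given exactly by an invariant measure on walls. In dimension three this is the analogue of the Liouville current, the starting point of the method of \cite{BR}. We do not prove that this measure is a limit of discrete ones, so approximability by cubulations remains open for these metrics. We also leave dimension five open.

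\subsection{The strategy}

The proof of Theorem~\ref{thm.rigid} has three steps.
\begin{itemize}
\item[i)] Negative type forces the drift of a random walk on $\G$ to be monotone in its Dirichlet form. This inequality survives the limit $\lambda\to1$. Differentiating it shows that the Gromov product is positive semidefinite on signed measures of total mass zero on $\partial X$.
\item[ii)] In constant curvature, a measure whose moments of order at most two vanish has a potential that decays to third order. For every other almost hyperbolic metric a quadratic term survives, and this term can be prescribed at will.
\item[iii)] The quadratic terms interact through a kernel of homogeneity $-4$. If $\dim\partial X>4$, the interaction dominates the self-energy of the measures, and it can be made negative.
\end{itemize}

Several ingredients come from elsewhere. In i) we use the variational formula for the speed of a Hilbert cocycle (see \cite{EO}), and the potential of the stationary measure in the manner of Benoist and Quint \cite{BQ}. The quadratic term in ii) is a relative of the obstruction to smoothness of the Anosov splitting studied by Hurder and Katok \cite{HK}. The tensor in Lemma~\ref{lem.zero} is modelled on the curvature of Kanai's connection \cite{Kan}. The passage from conformal dynamics to constant curvature is Theorem~\ref{thm.yue} below. Theorem~\ref{thm.flex} uses the IMS localization of spectral theory, and the description of actions on $\Hy^\infty$ by kernels \cite{MP}.

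\subsection*{Organization}
Section~\ref{sec.prelim} fixes notation and collects standard facts. Step i) is carried out in Section~\ref{sec.pos}. Section~\ref{sec.exp} contains the expansions that we use in Section~\ref{sec.high} for steps ii) and iii). Theorem~\ref{thm.flex} is proved in Section~\ref{sec.low}, and Section~\ref{sec.q} lists some questions.

\section{Preliminaries}\label{sec.prelim}

Throughout, $M$ is closed, of dimension $n=N+1$ and curvature at most $-1$.

\subsection{Charges}
Let $b_\xi$ be the Busemann function of $\xi\in\partial X$, decreasing towards $\xi$, with $b_\xi(o)=0$. Gromov products satisfy
\begin{equation}\label{eq.gromov}
(\xi|\eta)_x=(\xi|\eta)_o+\tfrac12\bigl(b_\xi(x)+b_\eta(x)\bigr),\qquad
(\xi|\eta)_o=-\tfrac12\min_X(b_\xi+b_\eta),
\end{equation}
and the minimum is attained along the geodesic $(\xi,\eta)$. For finite signed measures on $\partial X$ we put
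\[
I(\mu,\mu')=\iint(\xi|\eta)_o\,d\mu(\xi)\,d\mu'(\eta),
\]
and we write $\|\mu\|$ for the total variation. A \emph{charge} is a signed measure of total mass zero. On charges, $I$ depends neither on $o$ nor on the additive normalization of the $b_\xi$ in \eqref{eq.gromov}. A measure $\mu$ is \emph{regular} if
\[
\|\mu\|_x:=\|\mu\|+\sup_\eta\int(\xi|\eta)_x\,d|\mu|(\xi)
\]
is finite for some, hence every, $x\in X$.

\subsection{Almost hyperbolic manifolds}\label{sub.almost}
A constant is \emph{uniform} if it works for all $\ep$-almost hyperbolic $n$-manifolds once $\ep$ is small enough. How small may depend on the estimate, for instance on the number of derivatives involved; each theorem uses finitely many estimates. Constants are uniform unless they are denoted $C_M$. Put $\kappa=\sqrt{1+\ep}$.

We use two standard consequences of the Jacobi equation and its derivatives. First, the derivatives of each positive order of Busemann functions, and of $d$ on $\{d\ge1\}\subset X\times X$, are uniformly bounded. Second, the map that moves a horosphere a distance $t$ towards its center is $e^{-t}$-Lipschitz, and its derivatives of each positive order are $O(e^{-t})$.

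Given a sequence of manifolds with $\ep\to0$ and a base frame in each, we identify their universal covers with $\Hy^n$ by exponential maps, and their boundaries with $\partial\Hy^n$ by geodesic rays. Metrics and Busemann functions then converge smoothly on compact sets. We refer to $\Hy^n$ as \emph{the model}, and use upper half-space coordinates $(y,h)\in\R^N\times\R_+$ on it. Several objects below are limits as $t\to\infty$, at a uniform rate, of objects defined at a finite time $t$. Such objects converge to their counterparts in the model.

\subsection{Jacobi fields}
For $v\in T^1X$ let $\gamma_v$ be its geodesic, $v^\pm=\gamma_v(\pm\infty)$, and $v_t=\dot\gamma_v(t)$. Let $E_v$ be the space of perpendicular Jacobi fields along $\gamma_v$ that are bounded in negative time. We identify $E_{v_t}$ with $E_v$. This space has the norms $|J|_t=|J(t)|$, and
\begin{equation}\label{eq.rauch}
e^{t}|J|_s\le|J|_{s+t}\le e^{\kappa t}|J|_s\qquad(t\ge0).
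\end{equation}
We use the same notation for the induced norms on tensors, and $|\cdot|$ means $|\cdot|_0$. Evaluation at time $0$ identifies $E$ with the smooth bundle $v^\perp$ over $T^1M$. The identifications above then form a cocycle $A^t_v\colon v^\perp\to v_t^\perp$, and $A^1$ is H\"older with uniform exponent and constant.

\begin{theorem}[Kanai, Yue, Sadovskaya \cite{Kan,Yue,Sa}, using \cite{BCG}]\label{thm.yue}
If $n\ge3$ and $\sup_{v,t}\|A_v^t\|\,\|(A^t_v)^{-1}\|<\infty$, then $M$ has constant curvature.
\end{theorem}

The hypothesis holds if $\Sym^2E^*$ or $\Sym^2E$ has a flow-invariant line field that is everywhere close to the line spanned by the metric.

\begin{lemma}\label{lem.irred}
Given $n\ge3$ and $\alpha>0$, the following holds for small $\ep$. If $\Sym^2E^*$ has a flow-invariant $\alpha$-H\"older subbundle other than $0$ and itself, then $M$ has constant curvature.
\end{lemma}

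\begin{proof}
For $v,w$ on one strong stable or strong unstable manifold, consider the usual holonomy (see \cite{KS})
\[
h_{v,w}=\lim_{t\to\pm\infty}(A^t_w)^{-1}\circ\iota_{v_t,w_t}\circ A^t_v,
\]
where $\iota$ is a smooth identification of nearby fibers. By \eqref{eq.rauch}, $A^t$ has distortion at most $e^{(\kappa-1)|t|}$, while $d(v_t,w_t)=O(e^{-|t|})$. So the limit exists, at a uniform exponential rate. An invariant $\alpha$-H\"older subbundle $\calR$ is preserved by $h_{v,w}$ once $2(\kappa-1)<\alpha$. Indeed, its fibers at $v_t$ and $w_t$ make an angle at most $C_Me^{-\alpha|t|}$, and pulling back multiplies this by $O(e^{2(\kappa-1)|t|})$.

Take a sequence of examples with $\ep\to0$ and arbitrary base vectors $v$, and pass to a subsequence along which $\calR_v$ converges. Consider a cyclic chain of oriented geodesics in the model, starting at $\gamma_v$, in which consecutive geodesics share their forward or their backward endpoint. The same boundary points give a chain in each $X$. Hence the limit of $\calR_v$ is invariant under the holonomy of the chain in the model. Up to scalars these holonomies give all of $\mathrm{SO}(N)$, because the two horospherical subgroups generate $\mathrm{SO}^+(n,1)$. So the limit is the line of scalar forms or the hyperplane of traceless forms.

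Thus, for small $\ep$, either $\calR$ or its annihilator is a line field that is everywhere close to the metric, and Theorem~\ref{thm.yue} applies.
\end{proof}

\section{Positivity at infinity}\label{sec.pos}

No pinching is needed in this section.

\begin{proposition}\label{prop.pos}
If $M$ is asymptotically of negative type, then $I(\mu,\mu)\ge0$ for every regular charge $\mu$.
\end{proposition}

The constant $A$ in Definition~\ref{def.neg} is not controlled as $\lambda\to1$, so we cannot pass to the limit in Gromov products. We pass to the limit in drifts instead.

Call a probability measure $p$ on $\G$ \emph{admissible} if it is symmetric and has finite generating support. Let $(w_k)$ be its random walk and $\sfL(p)=\lim_k\frac1k\mathbb E\,d(o,w_ko)$ its drift. Put $\beta(g,\alpha)=\int b_\xi(go)\,d\alpha(\xi)$, extended linearly in $g$. There is a unique $p$-stationary probability measure $\nu_p$ on $\partial X$ \cite{Kai}, and Furstenberg's formula reads $\sfL(p)=\beta(p,\nu_p)$. The measure $\nu_p$ has full support, and by \cite{BHM} there are $C,c>0$, depending on $M$ and $p$, with
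\begin{equation}\label{eq.frostman}
\nu_p\{\xi:(\xi|x)_o\ge r\}\le Ce^{-cr}\qquad(x\in X\cup\partial X,\ r\ge0).
\end{equation}
In particular $\nu_p$ is regular, and $\eta\mapsto\int(\xi|\eta)_o\,d\nu_p(\xi)$ is continuous.

\begin{lemma}\label{lem.energy}
For an affine isometric action of $\G$ on a Hilbert space and an admissible $p$, put $e_p(y)=\sum_gp(g)\|gy-y\|^2$. Then $\lim_k\frac1k\mathbb E\|w_ky-y\|^2=\inf e_p$ for every $y$.
\end{lemma}

\begin{proof}
This is known \cite{EO}, and we recall the argument. Let $P$ be the $p$-average of the linear parts of the action, a self-adjoint contraction, and let $m=\sum p(g)(gy-y)$. Then
\begin{align*}
\mathbb E\|w_ky-y\|^2&=k\,e_p(y)-2\sum_{j=0}^{k-2}(k-1-j)\langle P^jm,m\rangle,\\
e_p(y+z)&=e_p(y)-4\langle m,z\rangle+2\langle(1-P)z,z\rangle .
\end{align*}
By the spectral theorem, the limit and the infimum both equal $e_p(y)-2\|(1-P)^{-1/2}m\|^2$.
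\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.pos}]
Fix an admissible $p_0$ and put $\nu=\nu_{p_0}$. Suppose first that $\mu=\sum_xa_x\,x\nu$ is a finite sum over $x\in\G$ with $\sum a_x=0$. Define
\[
r(g)=-\sum_{x^{-1}x'=g}a_xa_{x'},
\]
a symmetric function with sum zero. Let $p$ be an average of convolution powers of $p_0$ whose support contains that of $r$. Then $\nu_p=\nu$, and $p_s=p+sr$ is admissible for small $s>0$. In any Hilbert action,
\[
e_{p_s}(y)-e_p(y)=-s\sum_{x,x'}a_xa_{x'}\|xy-x'y\|^2=2s\Bigl\|\sum_xa_x\,xy\Bigr\|^2\ge0 .
\]
So Lemma~\ref{lem.energy} and Definition~\ref{def.neg} give $\sfL(p_s)\ge\lambda^{-2}\sfL(p)$ for every $\lambda>1$. Hence $\sfL(p_s)\ge\sfL(p)$.

By \eqref{eq.gromov}, every probability measure $\alpha$ on $\partial X$ satisfies
\[
2I(g^{-1}\alpha,\nu)-2I(\alpha,g\nu)=\beta(g,\alpha)-\beta(g^{-1},\nu).
\]
Averaging over $p$ gives $2I(p*\alpha-\alpha,\nu)=\beta(p,\alpha)-\sfL(p)$. For $\alpha=\nu_s:=\nu_{p_s}$ this becomes
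\[
\sfL(p_s)-\sfL(p)=s\bigl(\beta(r,\nu_s)-2I(r*\nu_s,\nu)\bigr).
\]
As $s\to0$ we have $\nu_s\to\nu$ weakly, by uniqueness of the stationary measure. Therefore $\beta(r,\nu)-2I(r*\nu,\nu)\ge0$. On the other hand, for $g=x^{-1}x'$, \eqref{eq.gromov} gives
\[
2I(x\nu,x'\nu)=2I(\nu,g\nu)-\beta(g^{-1},\nu)+\beta(x^{-1},\nu)+\beta(x'^{-1},\nu).
\]
Summing against $a_xa_{x'}$ kills the last two terms, so $2I(\mu,\mu)=\beta(r,\nu)-2I(r*\nu,\nu)\ge0$.

Now let $\mu$ be any regular charge. Choose Borel maps $g_k\colon\partial X\to\G$ with finite image such that $g_k(\xi)o$ is within $\operatorname{diam}M$ of the point at distance $k$ on $[o,\xi)$. The first case applies to $\int g_k(\xi)\nu\,d\mu(\xi)$, and gives
\begin{equation}\label{eq.approx}
\iint I\bigl(g_k(\xi)\nu,g_k(\eta)\nu\bigr)\,d\mu(\xi)\,d\mu(\eta)\ge0 .
\end{equation}
We have the identity $(\xi'|y)_o-(x|y)_o=(\xi'|y)_x-(\xi'|o)_x$. Using it twice, \eqref{eq.frostman} shows that $(\xi'|\eta')_o-(go|g'o)_o$ has exponential tails under $g\nu\times g'\nu$, with constants independent of $g,g'$. So the integrand in \eqref{eq.approx} is at most $(\xi|\eta)_o$ plus a constant. Since $g_k(\xi)\nu\to\delta_\xi$, the same tail bound shows that it converges to $(\xi|\eta)_o$ for $\xi\ne\eta$. Dominated convergence finishes the proof.
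\end{proof}

\section{Expansions at infinity}\label{sec.exp}

From now on $M$ is $\ep$-almost hyperbolic with $\ep$ small. Fix $v\in T^1X$ and write $\gamma=\gamma_v$. Let $b$ be the Busemann function of $v^-$ with $b(\gamma(t))=t$. Let $\pi_s$ be the projection onto the horosphere $\{b=s\}$ along the geodesics issuing from $v^-$.

For a function $f$ on $X$, we write $f\preceq e^{-at}$ if for all $R,k$ and $\delta>0$ there is a uniform $C$ with
\[
\|f\|_{C^k(B(\gamma(t),R))}\le Ce^{-(a-\delta)t}\qquad\text{for all }t\ge0 .
\]
If the derivatives of $f$ of each positive order are uniformly bounded on these balls, then by interpolation it suffices to check this for $k=0$.

\subsection{Potentials of charges}
We first recall non-stationary linearization \cite{GK,Sa}.

\begin{lemma}\label{lem.Z}
There is a smooth map $Z_v\colon X\to E_v$, constant on geodesics issuing from $v^-$, such that $Z_{v_t}=Z_v$, $Z_v|_\gamma=0$, and $dZ_v(J(t))=J$ for $J\in E_v$. On $B(\gamma(t),R)$ its $C^k$-norm with respect to $|\cdot|_t$ is uniformly bounded. It converges to its counterpart in the model.
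\end{lemma}

\begin{proof}
Let $z_s$ be the orthogonal projection of $\exp_{\gamma(s)}^{-1}\circ\,\pi_s$ to $v_s^\perp\cong E_v$. Near $\gamma$ we have $z_{s-1}=z_s+F_s(z_s)$. With respect to $|\cdot|_s$, the map $F_s$ is defined on a ball of uniform size, has uniformly bounded derivatives, and vanishes to second order at $0$. On $B(\gamma(0),R)$ the $C^k$-norm of $z_{-L}$ is $O(e^{-L})$ with respect to $|\cdot|_{-L}$. So that of $z_{-L-1}-z_{-L}$ is $O(e^{(\kappa-2)L})$ with respect to $|\cdot|_0$. The same holds for steps shorter than $1$. We put $Z_v=\lim_{L\to\infty}z_{-L}$.
\end{proof}

In the model, if $v$ points upwards at $(\xi,1)$, then
\begin{equation}\label{eq.Zmodel}
Z_v(y,h)=\frac{y-\xi}{|y-\xi|^2+h^2}.
\end{equation}

\begin{lemma}\label{lem.taylor}
Let $a\in\{2,3\}$. Suppose that the derivatives of $f$ of each positive order are uniformly bounded, and that $\langle\nabla f,\nabla b\rangle\preceq e^{-at}$. Then there is a polynomial $P$ on $E_v$ of degree less than $a$, whose non-constant coefficients are uniformly bounded, such that $f-P\circ Z_v\preceq e^{-at}$.
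\end{lemma}

\begin{proof}
For integers $j\ge0$ put $f_j=f\circ\pi_j$. Near $\gamma$ this is a function of $Z_v$; let $P_j$ be its Taylor polynomial of degree $a-1$ at $0$. On fixed balls about $\gamma(j)$, both $f-f_j$ and $f_{j+1}-f_j$ have $C^k$-norm $O(e^{-(a-\delta)j})$. So the coefficients of $P_{j+1}-P_j$ are $O(e^{-(a-\delta)j})$ with respect to $|\cdot|_j$.

Let $t\ge0$ be an integer. On $B(\gamma(t),R)$ we have $|Z_v|_j\le Ce^{\kappa(j-t)}$ for $j\ge t$, and $|Z_v|_j\le Ce^{j-t}$ for $j\le t$. The first bound gives
\[
\sum_{j\ge t}|(P_{j+1}-P_j)\circ Z_v|\le C\sum_{j\ge t}e^{-(a-\delta)j}e^{(a-1)\kappa(j-t)}\le Ce^{-(a-\delta)t}.
\]
In particular $P_j$ converges to a polynomial $P$ with $P-P_0$ uniformly bounded. The second bound, and Taylor's theorem for $f_0$ and for each $f_{j+1}-f_j$, give
\[
|f_t-P_t\circ Z_v|\le Ce^{-at}+C\sum_{j<t}e^{-(a-\delta)j}e^{a(j-t)}\le Ce^{-(a-\delta)t}.
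\]
This is the required estimate for $k=0$, and interpolation gives the rest.
\end{proof}

Let $S(v)\subset\partial X$ be the set of endpoints of the rays from $\gamma(0)$ that make an angle at most $\pi/2$ with $-v$. The sets $S(v_t)$ increase with $t$, and every compact subset of $\partial X\smallsetminus\{v^+\}$ lies in one of them.

For $\xi\in S(v)$ let $\beta_\xi=b_\xi-b+\mathrm{const}$. Angle comparison gives $\nabla\beta_\xi\preceq e^{-t}$. Since $|\nabla b_\xi|=|\nabla b|=1$, we have
\begin{equation}\label{eq.eikonal}
\langle\nabla\beta_\xi,\nabla b\rangle=-\tfrac12|\nabla\beta_\xi|^2 .
\end{equation}
By Lemma~\ref{lem.taylor}, for a suitable constant there is a uniformly bounded $q_v(\xi)\in E_v^*$ with
\begin{equation}\label{eq.q}
\beta_\xi-q_v(\xi)\circ Z_v\preceq e^{-2t}.
\end{equation}
In particular $\beta_\xi\preceq e^{-t}$.

\begin{definition}
A charge $\mu$ on $S(v)$ is \emph{balanced} if $\int q_v\,d\mu=0$. It is \emph{null} if moreover its second moment $M_v(\mu)=\int q_v\otimes q_v\,d\mu\in\Sym^2E_v^*$ vanishes. Its \emph{potential} is $u_\mu=\int\beta_\xi\,d\mu(\xi)$, which equals $\int b_\xi\,d\mu(\xi)$ up to a constant.
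\end{definition}

Suppose that $\|\mu\|\le1$. If $\mu$ is balanced, then $u_\mu\preceq e^{-2t}$ by \eqref{eq.q}. If $\mu$ is null, then \eqref{eq.q} also gives
\begin{equation}\label{eq.second}
\int\nabla^i\beta_\xi\otimes\nabla^j\beta_\xi\,d\mu(\xi)\preceq e^{-3t}\qquad(i,j\ge0).
\end{equation}
In that case \eqref{eq.eikonal} allows us to apply Lemma~\ref{lem.taylor} to $u_\mu$ with $a=3$. The resulting polynomial has no constant or linear term, because $u_\mu\preceq e^{-2t}$. So there is a quadratic form $T_v(\mu)\in\Sym^2E_v^*$ with
\begin{equation}\label{eq.T}
u_\mu-T_v(\mu)\circ Z_v\preceq e^{-3t}.
\end{equation}
Differentiating \eqref{eq.q} and \eqref{eq.T} at $\gamma(t)$, we get for $|J|=1$
\begin{equation}\label{eq.limits}
\begin{aligned}
q_v(\xi)(J)&=db_\xi(J(t))+O(e^{-t/2}),\\
T_v(\mu)(J)&=\tfrac12\nabla^2u_\mu(J(t),J(t))+O(e^{-t/2}).
\end{aligned}
\end{equation}
Thus $q_v$, $M_v$ and $T_v$ do not change when $v$ is replaced by $v_t$. This extends the definitions to all $\xi\ne v^+$ and to all charges whose support avoids $v^+$. Also, $q_v$ converges to its counterpart in the model. If $v$ points upwards at $(0,1)$, then $S(v)$ is the unit ball of $\R^N$ and $q_v(\xi)=-2\xi$.

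\subsection{The interaction of two charges}

\begin{proposition}\label{prop.pair}
For every $R$ there are uniform $t_0$ and $C$ such that the following holds. Let $t\ge t_0$, and let $m$ be a point of the geodesic $(v^-,w^-)$ within distance $R$ of both $\gamma_v(t)$ and $\gamma_w(t)$. Let $W$ be the Hessian of $b_{v^-}+b_{w^-}$ on the normal space to this geodesic at $m$. Let $\mu$ be a null charge on $S(v)$ and $\mu'$ a balanced charge on $S(w)$.
\begin{enumerate}
\item If $T_v(\mu)=0$, then $|I(\mu,\mu')|\le Ce^{-9t/2}\|\mu\|\|\mu'\|$.
\item If $\mu'$ is null, then
\[
\Bigl|I(\mu,\mu')-\tfrac12\bigl\langle\nabla(T_v(\mu)\circ Z_v),\,W^{-1}\nabla(T_w(\mu')\circ Z_w)\bigr\rangle_m\Bigr|\le Ce^{-9t/2}\|\mu\|\|\mu'\|.
\]
\end{enumerate}
\end{proposition}

The two gradients are normal to the geodesic, since $Z_v$ and $Z_w$ are constant on it.

\begin{proof}
We may assume $\|\mu\|=\|\mu'\|=1$, and we suppress the arbitrarily small losses $\delta$ in exponents. Let $f_0=b_{v^-}+b_{w^-}$ and let $\Delta$ be a small normal disk at $m$. Note that $W\ge2$. For $t\ge t_0$, $\xi\in S(v)$ and $\eta\in S(w)$, the geodesic $(\xi,\eta)$ crosses $\Delta$. By \eqref{eq.gromov},
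\[
I(\mu,\mu')=-\tfrac12\iint\Phi(\beta_\xi+\beta'_\eta)\,d\mu(\xi)\,d\mu'(\eta),\qquad\Phi(f)=\min_\Delta(f_0+f),
\]
where $\beta'_\eta$ is defined using $w$. Apply the implicit function theorem and Taylor's formula to $s\mapsto\Phi(sf)$. For a fixed large $k$ and small $f$ we obtain
\[
\Phi(f)=\Phi(0)+f(m)-\tfrac12\langle\nabla^\perp f,W^{-1}\nabla^\perp f\rangle_m+\Phi_3(f)+\Phi_4(f)+O(\|f\|_{C^k}^5),
\]
where $\Phi_i$ is a homogeneous polynomial of degree $i$ in the jet of $f$ at $m$, with uniformly bounded coefficients.

The remainder contributes $O(e^{-5t})$. Sort the other terms by their bidegree $(i,j)$ in $(\beta_\xi,\beta'_\eta)$. Those with $i=0$ or $j=0$ integrate to zero. Each remaining monomial integrates to the product of a $\mu$-integral and a $\mu'$-integral. Each factor is $O(e^{-2t})$, because both charges are balanced. A factor is $O(e^{-3t})$ if its degree is $3$, or if its degree is $2$ and the charge is null, by \eqref{eq.second}.

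In case (1), the $\mu$-factors of degree $1$ are also $O(e^{-3t})$, by \eqref{eq.T}, so every term is $O(e^{-5t})$. In case (2), only the term $\frac12\langle\nabla^\perp u_\mu,W^{-1}\nabla^\perp u_{\mu'}\rangle$ of bidegree $(1,1)$ can be larger, and \eqref{eq.T} gives the stated formula.
\end{proof}

\section{The high-dimensional case}\label{sec.high}

\subsection{The bundle of quadratic terms}
Define
\[
\calR_v=\{T_v(\mu):\mu\text{ is a regular null charge whose support avoids }v^+\}\subset\Sym^2E^*_v .
\]
This field of subspaces is invariant under $\G$ and under the flow.

We will need to adjust moments. The map $q_v$ is uniformly close on $S(v)$ to its counterpart in the model, and Dirac masses are limits of regular probability measures. So there are finitely many regular probability measures on $S(v)$ with the following property: any prescribed moments of $q_v$ of orders $0$, $1$ and $2$ are realized by a unique linear combination of them, with uniformly bounded dependence on the moments.

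\begin{lemma}\label{lem.bundle}
$\calR$ is a subbundle of $\Sym^2E^*$, and it is H\"older with an exponent depending only on $n$. Moreover, for every $v$ and $T\in\calR_v$ there is a null charge $\mu$ on $S(v)$, depending measurably on $(v,T)$, with $T_v(\mu)=T$ and $\|\mu\|_{\gamma_v(0)}\le C_M|T|$.
\end{lemma}

\begin{proof}
We first show that $\dim\calR_v$ depends only on $v^+$. Let $w^+=v^+$, and shift $w$ so that $d(\gamma_v(t),\gamma_w(t))\to0$. The expansions \eqref{eq.q} of $b_\xi-b_{\xi'}$ for $v$ and for $w$ hold on the same balls. Differentiating them at $\gamma_w(t)$ gives, for $J\in E_w$,
\[
\bigl(q_w(\xi)-q_w(\xi')\bigr)(J)=\lim_{t\to\infty}\bigl(q_v(\xi)-q_v(\xi')\bigr)\bigl(dZ_v(J(t))\bigr).
\]
So $q_w$ is an affine function of $q_v$, and conversely. Hence $v$ and $w$ have the same null charges. By \eqref{eq.T} and \eqref{eq.rauch}, $T_v(\mu)=0$ if and only if the oscillation of $u_\mu$ on $B(\gamma_v(t),R)$ is $O(e^{-5t/2})$, for either $R=1$ or $R=2$. So $T_v$ and $T_w$ have the same kernel, and therefore the same rank.

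Next we use an elementary fact. If $|F-F_t|\le Ce^{-t/2}$ and $F_t$ is $\alpha$-H\"older with constant $Ce^{ct}$ for all $t\ge0$, then $F$ is H\"older with exponent $\alpha/(1+2c)$. By \eqref{eq.limits}, it shows that $q_v(\xi)$ is H\"older in $v$, locally uniformly in $\xi\ne v^+$, with an exponent depending only on $n$.

Let $\mu$ be a regular null charge for $v$. By adjusting moments with fixed measures, we extend it to a family of regular null charges $\mu_w$, for $w$ near $v$, which is H\"older in total variation. The elementary fact and \eqref{eq.limits} show that $w\mapsto T_w(\mu_w)$ is H\"older, again with an exponent depending only on $n$. So a basis of $\calR_v$ extends to independent H\"older local sections of $\calR$.

In particular $\dim\calR$ defines a lower semicontinuous $\G$-invariant function on $\partial X$. The action on $\partial X$ is minimal, so this function is constant, and the local sections are local frames. Finitely many of them cover $T^1M$. They provide the charges in the statement, except that these are supported in $S(v_\tau)$ for some $\tau$ depending only on $M$. Applying this to $v_{-\tau}$ finishes the proof.
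\end{proof}

\begin{lemma}\label{lem.zero}
If $n\ge3$ and $\calR=0$, then $M$ has constant curvature.
\end{lemma}

\begin{proof}
For $A\in\Sym^2E_v^*$ choose, linearly in $A$, a regular balanced charge $\sigma_v(A)$ on $S(v)$ with second moment $A$ and $\|\sigma_v(A)\|\le C|A|$. For $A'\in\Sym^2E^*_{-v}$ put
\[
\Omega^L_v(A,A')=I\bigl(\sigma_{v_{-L}}(A),\,\sigma_{(-v)_{-L}}(A')\bigr).
\]
The two charges have total variation at most $Ce^{2\kappa L}|A|$ and $Ce^{2\kappa L}|A'|$. Changing the depth $L$ of one of them by at most $1$ alters it by a regular null charge, and the quadratic term of this charge vanishes because $\calR=0$. By Proposition~\ref{prop.pair}(1), the value of $I$ changes by $O(e^{(4\kappa-9/2)L}|A||A'|)$. So $\Omega^L_v$ converges at a uniform rate to a bilinear form $\Omega_v$, and $\Omega_{v_t}=\Omega_v$.

We compute $\Omega$ in the model, with $v$ pointing upwards at $(0,1)$. Write $\eta=y/|y|^2$, so that $q_v(\xi)=-2\xi$ and $q_{-v}(\eta)=-2y$. Up to functions of one variable, $(\xi|\eta)_o$ equals
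\[
-\tfrac12\log\bigl(1-2\,\xi\cdot y+|\xi|^2|y|^2\bigr)=\xi\cdot y+(\xi\cdot y)^2-\tfrac12|\xi|^2|y|^2+O(|\xi|^3|y|^3).
\]
Hence, for any choice of the charges,
\[
16\,\Omega(A,A')=\tr(AA')-\tfrac12\tr A\,\tr A'.
\]
For fixed $L$, any sequence of choices with $\ep\to0$ subconverges weakly to a choice in the model. So $\Omega_v$ is uniformly close to this form when $\ep$ is small.

The Wronskian is a flow-invariant duality between $E_v$ and $E_{-v}$. It turns $\Omega_v$ into a flow-invariant endomorphism of $\Sym^2E_v^*$. In the model this is a multiple of $A\mapsto A-\frac12(\tr A)\mathrm{Id}$, which has the simple eigenvalue $1-N/2$ with eigenvector $\mathrm{Id}$. The corresponding eigenline of $\Omega_v$ is flow-invariant and everywhere close to the metric. Theorem~\ref{thm.yue} applies.
\end{proof}

Lemmas~\ref{lem.irred}, \ref{lem.bundle} and \ref{lem.zero} give step ii) of the introduction.

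\begin{corollary}\label{cor.full}
For $n\ge3$ and small $\ep$, if the curvature of $M$ is not constant, then $\calR=\Sym^2E^*$.
\end{corollary}

\subsection{A charge of negative energy}
For $z=(z_1,z')\in\R\times\R^{N-1}$ define
\[
Q_0(z)=\frac{z_1^2\,(z_1^2-|z'|^2)}{|z|^8}.
\]

\begin{lemma}\label{lem.slab}
If $N\ge5$ and $\theta>0$ is small, then $D=[0,\theta]\times[0,1]^{N-1}$ satisfies $\iint_{D\times D}Q_0(y-x)\,dx\,dy<0$.
\end{lemma}

\begin{proof}
The integral converges because $N>4$. Let $a$ be the autocorrelation of the indicator function of $[0,1]^{N-1}$. It is continuous, and $0\le a\le a(0)=1$. The integral equals
\[
2\int_0^\theta(\theta-s)\,s^{N-5}F(s)\,ds,\qquad F(s)=\int_{\R^{N-1}}a(sw)\frac{1-|w|^2}{(1+|w|^2)^4}\,dw .
\]
By Fatou's lemma, $\limsup_{s\to0}F(s)$ is at most a positive multiple of
\[
\int_0^\infty\frac{1-r^2}{(1+r^2)^4}\,r^{N-2}dr=\int_0^1\frac{1-r^2}{(1+r^2)^4}\bigl(r^{N-2}-r^{6-N}\bigr)dr,
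\]
where we substituted $r\mapsto1/r$ on $(1,\infty)$. For $N>4$ this lies in $[-\infty,0)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm.rigid} and \ref{thm.cub}]
Manifolds of constant curvature are asymptotically of negative type by \cite{FH}. For the converse, suppose that $N\ge5$, that $\ep$ is small, and that the curvature of $M$ is not constant. By Proposition~\ref{prop.pos}, it suffices to find a regular charge $\mu$ with $I(\mu,\mu)<0$.

Fix $D$ as in Lemma~\ref{lem.slab}, a point $\infty\in\partial X$, and the horosphere $\{b_\infty=0\}$. Using its intrinsic exponential map at $o$, we regard $D$ as a subset of this horosphere. For $x\in D$, let $v(x)$ be the unit vector at $x$ pointing to $\infty$, and write $\gamma_x=\gamma_{v(x)}$ and $\xi_x=v(x)^-$. Let $e_x\in E^*_{v(x)}$ be the differential of the first coordinate of $D$, and put $\ell_x=e_x\circ Z_{v(x)}$.

For $x\ne y$, let $m$ be the point of the geodesic $(\xi_x,\xi_y)$ where $b_\infty$ is smallest, and put $s=b_\infty(m)$. Then $m$ is within a universal distance of $\gamma_x(-s)$ and of $\gamma_y(-s)$. Moreover $s\ge-C$ and $e^s\le C|x-y|^{-1}$. With $W$ as in Proposition~\ref{prop.pair}, define
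\[
Q_M(x,y)=\tfrac12\bigl\langle\nabla(\ell_x^2),W^{-1}\nabla(\ell_y^2)\bigr\rangle_m .
\]
We take $\ep$ so small that $4\kappa<9/2$. Since $|e_x|_{-s}\le Ce^{\kappa s}$, Lemma~\ref{lem.Z} gives
\begin{equation}\label{eq.dom}
|Q_M(x,y)|\le Ce^{4\kappa s}\le C|x-y|^{-9/2},
\end{equation}
with a uniform constant.

We compute this kernel in the model, where $\xi_x=x$. Put $z=y-x$. By \eqref{eq.Zmodel}, $\ell_x(m)=-\ell_y(m)=z_1/|z|^2$. Normalize $b_x$ as $(y',h)\mapsto\log\bigl((|y'-x|^2+h^2)/h\bigr)$. Then $\partial_{x_1}b_x=-2\ell_x$ and $\min(b_x+b_y)=2\log|z|$. Taking the mixed derivative of this minimum gives
\[
-4\langle\nabla\ell_x,W^{-1}\nabla\ell_y\rangle_m=\partial_{x_1}\partial_{y_1}\bigl(2\log|z|\bigr)=\frac{2(z_1^2-|z'|^2)}{|z|^4}.
\]
So in the model the kernel is $Q_0(y-x)$. As $\ep\to0$, $Q_M$ converges to it off the diagonal. By \eqref{eq.dom}, dominated convergence and Lemma~\ref{lem.slab},
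\begin{equation}\label{eq.negative}
\iint_{D\times D}Q_M(x,y)\,dx\,dy<0
\end{equation}
as soon as $\ep$ is small in terms of $n$.

From now on $M$ is fixed. Let $L>0$. By Corollary~\ref{cor.full} and Lemma~\ref{lem.bundle}, there are null charges $\mu_x$ on $S(v(x)_{-L})$, measurable in $x$, with
\[
T_{v(x)}(\mu_x)=e_x\otimes e_x,\qquad\|\mu_x\|_{\gamma_x(-L)}\le C_Me^{2\kappa L}.
\]
We claim that
\begin{equation}\label{eq.error}
|I(\mu_x,\mu_y)-Q_M(x,y)|\le C_Me^{4\kappa L}e^{-9(L-s)/2}\le C_Me^{(4\kappa-9/2)L}|x-y|^{-9/2}.
\end{equation}
If $L-s\ge t_0$, this is Proposition~\ref{prop.pair}(2) with $t=L-s$. If $L-s<t_0$, each term satisfies the bound separately. For $Q_M$ this follows from \eqref{eq.dom}. For the other term, computing $I$ with base point $\gamma_x(-L)$ gives $|I(\mu_x,\mu_y)|\le\|\mu_x\|_{\gamma_x(-L)}\|\mu_y\|\le C_Me^{4\kappa L}$.

The charge $\mu=\int_D\mu_x\,dx$ is regular. Since $9/2<N$, \eqref{eq.error} shows that $I(\mu,\mu)$ converges to the integral \eqref{eq.negative} as $L\to\infty$. So $I(\mu,\mu)<0$ for large $L$. This proves Theorem~\ref{thm.rigid}, and Theorem~\ref{thm.cub} follows.
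\end{proof}

\section{The low-dimensional case}\label{sec.low}

In this section $N\le3$ and $\tau=1/4$. Fix $\infty\in\partial X$, let $b=b_\infty$, and let $\partial$ denote differentiation along $\nabla b$. Put $\mathsf D=\partial-\tau$, and let $\mathsf D^*$ be its transpose on distributions. We consider the smooth kernel and the quadratic form
\[
G(x,y)=-\mathsf D_x\mathsf D_y\bigl(2\cosh d(x,y)\bigr)^\tau,\qquad Q(f)=\langle f\otimes f,G\rangle .
\]
Here $\|f\|$ denotes the norm in the dual $H^{-3}(X)$ of the Sobolev space $H^3(X)$. The main step is the following.

\begin{proposition}\label{prop.Q}
For small $\ep$, every $f\in H^{-3}(X)$ with $\mathsf D^*f=0$ satisfies $Q(f)\ge0$.
\end{proposition}

We prove it by localizing a strict inequality in the model. The next lemma makes this possible, and shows that $Q$ is a bounded form on $H^{-3}(X)$.

\begin{lemma}\label{lem.decay}
The derivatives of $G$ of order at most $3$ in each variable are $O(e^{-1.7\,d(x,y)})$. If these derivatives of a kernel are bounded by $Ae^{-1.6\,d(x,y)}$, then it defines a bilinear form on $H^{-3}(X)$ of norm at most $CA$.
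\end{lemma}

\begin{proof}
Let $d=d(x,y)\ge1$, and let $\theta_x,\theta_y$ be the angles at $x,y$ of the triangle with vertices $x,y,\infty$. Comparison with $\Hy^2$ gives $\tan(\theta_x/2)\tan(\theta_y/2)\le e^{-d}$. We have
\[
\mathsf D_x\mathsf D_ye^{\tau d}=e^{\tau d}\bigl(\tau^2(1-\cos\theta_x)(1-\cos\theta_y)+\tau\,\partial_x\partial_yd\bigr),
\]
and $|\partial_x\partial_yd|\le\sin\theta_x\sin\theta_y/\sinh d$. Hence $e^{-\tau d}G=O(e^{-2d})$. This function has uniformly bounded derivatives of each order, so interpolation proves the first statement.

For the second, decompose with a partition of unity at unit scale. It then suffices to bound the operator with kernel $e^{-1.6\,d}$ on $L^2(X)$. We use Schur's test with the weight $e^{-Nb/2}$. If $d(x,y)=r$ and $(y|\infty)_x=u$, then $b(y)-b(x)=r-2u$. The points $y$ for which these two quantities are within $1$ of given values $r\ge u\ge0$ fill a volume $O(e^{N\kappa r-Nu})$. So
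\[
\int e^{-1.6\,d(x,y)}e^{-N(b(y)-b(x))/2}\,dy\le C\sum_{r\ge0}(1+r)\,e^{(N\kappa-N/2-1.6)r},
\]
which is uniformly bounded because $N\le3$.
\end{proof}

\begin{lemma}\label{lem.model}
In the model, every compactly supported $f\in H^{-3}$ with $\mathsf D^*f\in H^{-3}$ satisfies $\|f\|^2\le C\bigl(Q(f)+\|\mathsf D^*f\|^2\bigr)$.
\end{lemma}

\begin{proof}
Here $b=-\log h$ and $\mathsf D\phi=-h^{1-\tau}\partial_h(h^\tau\phi)$. Moreover $2hh'\cosh d=|y-y'|^2+h^2+h'^2$. We use the formula $A^\tau=c\int_0^\infty(1-e^{-uA})u^{-1-\tau}du$, take the Fourier transform of the Gaussian in $y-y'$, and replace $u$ by $u|k|^2$. This gives, with $c>0$,
\begin{equation}\label{eq.Qmodel}
Q(f)=c\int_{\R^N}\!\int_0^\infty\bigl|\bigl\langle f,\,e^{ik\cdot y}h^{-\tau}\omega_u(h|k|)\bigr\rangle\bigr|^2\,\frac{e^{-1/(4u)}\,du}{u^{1+\tau+N/2}}\,\frac{dk}{|k|^{N+2\tau}},
\end{equation}
where $\omega_u(r)=2ur^2e^{-ur^2}$. Put $\omega=\int_1^2\omega_u\,du$, so that $\int_0^\infty\omega(r)\,dr/r=1$.

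Let $\hat\psi(k,h)$ denote the Fourier transform in $y$. Then
\[
\|\psi\|_{H^3}^2\asymp\sum_{i+j\le3}\iint\bigl|(h|k|)^j(h\partial_h)^i\hat\psi\bigr|^2\,\frac{dh\,dk}{h^{N+1}} .
\]
Take $\psi$ with $\|\psi\|_{H^3}=1$ and with $\hat\psi$ smooth and compactly supported away from $k=0$. Such functions are dense in the unit sphere. Define $a$ and $\psi_1$ by
\[
a(k)=\int_0^\infty h^\tau\hat\psi\,\frac{dh}h,\qquad\hat\psi_1=a(k)\,h^{-\tau}\omega(h|k|).
\]
Since $0<N+2\tau<6$, Cauchy--Schwarz gives $\int|a(k)|^2|k|^{N+2\tau}dk\le C$. By \eqref{eq.Qmodel} we get $|\langle f,\psi_1\rangle|^2\le CQ(f)$. Since $\omega(r)=O(r^2)$ and $N+2\tau<4$, we also get $\|\psi_1\|_{H^3}\le C$.

The function $\rho=h^\tau(\hat\psi-\hat\psi_1)$ has integral zero against $dh/h$. So $\psi-\psi_1=\mathsf D\phi$, where
\[
h^\tau\hat\phi(k,h)=\int_h^\infty\rho(k,h')\frac{dh'}{h'}=-\int_0^h\rho(k,h')\frac{dh'}{h'} .
\]
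The weight $h^{-N-2\tau}(1+h|k|)^6$ behaves as a negative power of $h$ for $h|k|\le1$, and as a positive power for $h|k|\ge1$. Apply Hardy's inequality to the second formula in the first range, and to the first formula in the second range. This bounds the terms of $\|\phi\|_{H^3}$ with $i=0$, and the equation $\mathsf D\phi=\psi-\psi_1$ bounds the others. Hence
\[
|\langle f,\psi\rangle|\le|\langle f,\psi_1\rangle|+|\langle\mathsf D^*f,\phi\rangle|\le C\bigl(Q(f)^{1/2}+\|\mathsf D^*f\|\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.Q}]
Let $R\ge1$. The constants below do not depend on $R$, provided that $\ep$ is small in terms of $R$.

A ball of radius $R+3$ in $X$ can be identified with a subset of the model so that the fields $\nabla b$ correspond exactly: use exponential coordinates on one horosphere, and flow. As $\ep\to0$, the metric and the kernel $G$ converge smoothly in these coordinates. So the inequality of Lemma~\ref{lem.model} holds in $X$, with a larger constant, for distributions supported in a ball of radius $R+1$.

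Let $\varphi^s$ be the flow of $-\nabla b$. Let $\rho_0\ge0$ be a smooth function, equal to $1$ near $0$ and supported in $[0,1]$. Define $\tilde\chi\colon X\to L^2(X)$ by
\[
\tilde\chi(x)(p)=\int_0^R\rho_0\bigl(d(\varphi^sx,p)\bigr)\,ds .
\]
Its norm is at least $c\sqrt R$. Its derivatives of each positive order are bounded independently of $R$. Indeed, along horospheres the derivatives of the integrand decay exponentially in $s$, and along the flow only boundary terms appear. So $\chi=\tilde\chi/\|\tilde\chi\|_{L^2}$ has derivatives $O(R^{-1/2})$. Each function $\chi_p=\chi(\cdot)(p)$ is supported within distance $R+1$ of $p$.

Multiplication by a Hilbert-space-valued function, and pairing with one, are bounded on $H^{-3}$ in terms of its $C^3$-norm. Since $f=\langle\chi,\chi f\rangle$ and $\mathsf D^*(\chi_pf)=-(\partial\chi_p)f$, we obtain
\[
\int\|\chi_pf\|^2dp\ge c\|f\|^2,\qquad\int\|\mathsf D^*(\chi_pf)\|^2dp\le\frac CR\|f\|^2 .
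\]
The form $Q(f)-\int Q(\chi_pf)\,dp$ has kernel $\frac12G(x,y)\|\chi(x)-\chi(y)\|^2_{L^2}$. The second factor and its derivatives are $O((1+d(x,y))^2/R)$. So by Lemma~\ref{lem.decay} this form is $O(\|f\|^2/R)$. Applying the local inequality to each $\chi_pf$ and integrating, we get $Q(f)\ge(c-C/R)\|f\|^2$. It remains to choose $R$ large, and then $\ep$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.flex}]
Put $k_o(\xi,\eta)=e^{-2\tau(\xi|\eta)_o}$. We first show that
\[
k(\xi,\eta)=\frac{k_o(\xi,\eta)}{k_o(\xi,\infty)\,k_o(\eta,\infty)}
\]
is conditionally negative on $\partial X\smallsetminus\{\infty\}$. Let $\mu$ be a finitely supported charge on this set, and let $\mu_a$ be its projection to $\{b=a\}$ along the geodesics to $\infty$. Functions in $H^3(X)$ are bounded and $\frac12$-H\"older, since $n\le4$. As $a\to-\infty$, the support of $\mu_a$ has diameter $O(e^a)$. Hence $f=\int_\R e^{-\tau a}\mu_a\,da$ converges in $H^{-3}(X)$, and $\mathsf D^*f=0$.

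Put $K(x,y)=(2\cosh d(x,y))^\tau e^{-\tau b(x)-\tau b(y)}$. Integrating along the flow lines gives
\[
Q(f)=-\lim_{a\to\infty}\bigl\langle(\mu_a-\mu_{-a})^{\otimes2},K\bigr\rangle=-\iint k\,d\mu\,d\mu,
\]
because the terms involving $\mu_{-a}$ are $O(e^{(2\tau-1)a})$. By Proposition~\ref{prop.Q}, $k$ is conditionally negative. So $k(\xi,\eta)=\|y(\xi)-y(\eta)\|^2$ for a map $y$ into a separable Hilbert space $\mathcal H$.

Give $\R^2\oplus\mathcal H$ the Lorentzian form $\langle(a,c,y),(a',c',y')\rangle=ac'+a'c-2\,y\cdot y'$. The vectors
\[
w(\xi)=k_o(\xi,\infty)\,\bigl(1,\|y(\xi)\|^2,y(\xi)\bigr),\qquad w(\infty)=(0,1,0)
\]
satisfy $\langle w(\xi),w(\eta)\rangle=k_o(\xi,\eta)$. By \eqref{eq.gromov}, the rule $g\cdot w(\xi)=e^{\tau b_\xi(g^{-1}o)}w(g\xi)$ preserves these products. The span of the $w(\xi)$ contains the timelike vector $p=w(\xi_1)+w(\xi_2)$, for any $\xi_1\ne\xi_2$. So the rule defines an isometric action of $\G$ on the hyperbolic space of the closed span, which we extend to $\Hy^\infty$ if necessary. Finally,
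\[
\langle p,gp\rangle=\sum_{i,j}e^{\tau b_{\xi_j}(g^{-1}o)}\,k_o(\xi_i,g\xi_j)\asymp e^{\tau d(o,go)} .
\]
For the lower bound, note that for some $j$ the number $b_{\xi_j}(g^{-1}o)$ is within a constant of $d(o,go)$, and that for some $i$ the number $k_o(\xi_i,g\xi_j)$ is bounded below. Taking logarithms proves the theorem.
\end{proof}

\section{Questions and future directions}\label{sec.q}

In dimension five the kernel $Q_0$ is not locally integrable, and the sum in Lemma~\ref{lem.decay} diverges. So neither argument applies.

\begin{question}
Is there an almost hyperbolic $5$-manifold of non-constant curvature that is asymptotically of negative type, for arbitrarily small $\ep$?
\end{question}

By Theorem~\ref{thm.flex}, a positive answer to the next question would settle \cite[Question~10.3]{BR} near the hyperbolic metric. It is a special case of \cite[Question~10.6]{BR}.

\begin{question}
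Is every convex-cocompact action of a closed hyperbolic $3$-manifold group on $\Hy^\infty$ approximable by cubulations?
\end{question}

Proposition~\ref{prop.pos} holds for all negatively curved metrics, and complex hyperbolic distance is of negative type \cite{FH}.

\begin{question}
Is every closed negatively curved manifold of dimension at least six that is asymptotically of negative type real or complex hyperbolic, up to scale?
\end{question}

\end{document}
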